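\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eop}{\hfill$\blacksquare$\bigskip}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\begin{document}

\title{\bf AN $h$-PRINCIPLE FOR OPTICAL CAUSTICS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The rays of a wave front form a Lagrangian submanifold which is confined by
the eikonal equation. We ask how far its caustic can be simplified by moving
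the front while the medium stays fixed. In every dimension, for every Finsler
medium and every $m\geq 2$, we prove that a $C^0$-small Legendrian isotopy
removes all singularities of corank at least $m$ from a given compact interval
of time, unless there is a formal obstruction. In corank one a further
perturbation leaves only the singularities $A_k$ with $k\leq 5$. Under an
orientability assumption it leaves only folds, cusps and swallowtails, and
this list cannot be shortened. For example, every closed hypersurface in
$\R^4$ or $\R^8$ can be $C^1$-approximated by hypersurfaces whose caustics
have only these three singularities.

The proof rests on a general $h$-principle for differential relations on one
function which are not ample. As another corollary we disprove the hyperbolic
Carath\'eodory conjecture of V.~Ovsienko and S.~Tabachnikov.
\end{abstract}

\section{Introduction and statement of main results}

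\subsection{The problem and an informal account of the answer}

Let $M$ be a manifold of dimension $n+1$ carrying an optical medium, that is,
a Finsler metric with a complete geodesic flow. Let $Y\subset T^*M$ be the
unit cotangent bundle. A {\it wave front} is a closed Legendrian submanifold
$\Lambda\subset Y$. Its rays sweep out an immersed Lagrangian submanifold
$L\subset T^*M$, and the critical values of the projection $L\to M$ form the
{\it caustic} of the front. The inclusion $L\subset Y$ is the eikonal
equation. We study the following question.

\medskip\noindent
{\it How far can the singularities of the caustic be simplified by a
deformation of the front, if the medium stays fixed?}
\medskip

Without the eikonal equation the answer is known. M.~Entov \cite{En} showed
that, in the absence of a formal obstruction, a $C^0$-small Hamiltonian
isotopy reduces Lagrangian singularities to folds. He proved this for oriented
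surfaces and, in higher dimensions, within the class of singularities of
corank one. D.~\'Alvarez-Gavela \cite{AG} removed the restriction on the
corank. One motivation for \cite{En} was a question of V.~Arnold \cite{Ar}:
do the four cusps on the caustic of a perturbed circle survive an arbitrary
Hamiltonian isotopy? They do not. However, the isotopies of
\cite{En},\cite{AG} do not respect $Y$, so their result is no longer a system
of rays.

Systems of rays are more rigid. The four cusps persist by the four-vertex
theorem, and Y.~Chekanov \cite{Ch} found global restrictions which hold only
for optical caustics. For a surface in $\R^3$ the singularities of corank two
correspond to umbilic points. The smooth Carath\'eodory conjecture on their
number was disproved only recently, by an explicit example of L.~Alp\"oge
\cite{Al} (see also \cite{AU}).

We show that optical singularities of corank at least two are nevertheless
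soft, in all dimensions and all media, and that so are the singularities of
corank one beyond $A_5$. For parallelizable fronts in Euclidean space we find
the exact border between soft and rigid singularities. For general Lagrangian
submanifolds it lies at folds; in optics it lies at swallowtails.

\subsection{Optical families and their singularities: basic definitions}

Let $Y^{2n+1}$ be a cooriented contact manifold. A {\it Lagrangian
distribution} is a field of Lagrangian subspaces in the contact hyperplanes.
Recall that the velocity of a curve $V_t$ of Lagrangian subspaces is a
quadratic form on $V_t$.

\begin{defin}
{\rm Let $I$ be a circle or a compact interval, possibly a point. An
{\it optical family} is a smooth family $\{V_t\}$ of Lagrangian distributions
on $Y$, defined for $t$ in a neighborhood of $I$, whose velocity is a definite
form everywhere.}
\end{defin}

\begin{exam}\label{ex-rays}
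{\rm Let $Y$ be the unit cotangent bundle of a medium, $\Phi_t$ the geodesic
flow and $\pi:Y\to M$ the projection. Put $V_t=\ker d(\pi\circ\Phi_t)$. This
family is optical because the fibers of $Y$ are quadratically convex. The
Lagrangian projection of the rays of $\Lambda$ is the map
$(x,t)\mapsto\pi\Phi_t(x)$, and its differential has the kernel
$(T_x\Lambda\cap V_t)\times 0$.}
\end{exam}

\begin{exam}\label{ex-curv}
{\rm Suppose that $M$ is Riemannian. The connection splits each contact
hyperplane into two copies of a hyperplane in $TM$. The tangent plane to the
Legendrian lift of a cooriented hypersurface is then the graph of its shape
operator. The graphs of the scalar operators $\lambda\in\R\cup\infty$ form an
optical family, with $I$ a circle. They cut out the principal directions of
the hypersurface. For $M=\R^{n+1}$ this is the family of
Example~\ref{ex-rays}, with $t=1/\lambda$ running over all of $\R\cup\infty$.}
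\end{exam}

Let $\Lambda\subset Y$ be Legendrian. The {\it corank} of a point
$(x,t)\in\Lambda\times I$ is $\dim(T_x\Lambda\cap V_t)$, and the point is
{\it singular} if the corank is positive. Near a point of corank one the
singular set is the graph $t=\tau(x)$ of a smooth function, the {\it focal
time}. The {\it kernel lines} $T_x\Lambda\cap V_{\tau(x)}$ are locally spanned
by a smooth vector field $e$ (see Lemma~\ref{lem-soft}).

\begin{defin}
{\rm A point $(x,t)$ of corank one has {\it type} $A_k$, $2\leq k\leq\infty$,
if $k-1$ is the least $j\geq 1$ such that the derivative $e^j\tau$ is nonzero
at $x$.}
\end{defin}

The type does not depend on the choice of $e$ or on the parametrization of
$I$. For a generic front, $A_2$, $A_3$ and $A_4$ are the usual {\it folds},
{\it cusps} and {\it swallowtails} \cite{AGV}. All the restrictions on
singularities in Theorems A and B are open, so genericity can be added at the
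end.

\subsection{The main results}

Let $\{V_t\}_{t\in I}$ be an optical family on $Y$, and let $\Lambda\subset Y$
be a closed embedded Legendrian submanifold.

\bigskip\noindent
{\bf Theorem A} {\it Let $m\geq 2$. Suppose that $T\Lambda$ is homotopic,
through Lagrangian distributions along $\Lambda$, to a distribution $G$ such
that $\dim(G_x\cap V_t)<m$ for all $x\in\Lambda$ and $t\in I$.

Then an arbitrarily $C^0$-small Legendrian isotopy takes $\Lambda$ to a
submanifold all of whose singular points have corank less than $m$. The
isotopy can be supported in any neighborhood of the support of the homotopy.}

\bigskip
Any single Lagrangian distribution defines an optical family with $I$ a
point: rotate it by a compatible complex structure. For this family and $m=2$,
Theorem A is the theorem of \'Alvarez-Gavela \cite{AG} on the removal of
$\Sigma^2$-singularities, for closed submanifolds. In optics one has to
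control a continuum of distributions at once. Our proof uses neither wrinkles
nor surgery.

\bigskip\noindent
{\bf Theorem B} {\it Suppose that all singular points of $\Lambda$ have corank
one. Then after an arbitrarily $C^1$-small Legendrian isotopy they all have
types $A_k$ with $k\leq 5$.

If $\Lambda$ carries a continuous field of cubic forms which does not vanish
on any kernel line, then one can achieve $k\leq 4$.}

\bigskip
Both theorems also hold for closed Lagrangian submanifolds of symplectic
manifolds and Hamiltonian isotopies. In the proofs one uses the Lagrangian
neighborhood theorem and pulls the family back from $T^*\Lambda$ to
$J^1\Lambda$.

\subsection{Corollaries for hypersurfaces}

Let $N^n\subset M$ be a closed cooriented hypersurface. If there are no
conjugate points, then nothing obstructs the simplification on a finite
interval of time.

\begin{cor}\label{cor-noconj}
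Suppose that the medium has no conjugate points, and let $T>0$. Then $N$ can
be $C^1$-approximated by hypersurfaces whose rays have, for $|t|\leq T$, only
singularities $A_k$ with $k\leq 5$.
\end{cor}

\begin{cor}\label{cor-hyp}
Suppose that $M$ is Riemannian.

\noindent
(i) $N$ can be $C^1$-approximated by hypersurfaces with $n$ distinct principal
curvatures at every point if and only if $TN$ is a sum of line bundles.

\noindent
(ii) If $M=\R^{n+1}$ and $N$ is parallelizable, then $N$ can be
$C^1$-approximated by hypersurfaces whose entire caustic has only folds, cusps
and swallowtails. This applies to every closed hypersurface in $\R^4$ and in
$\R^8$.
\end{cor}

\subsection{Lagrangian collapse}

Arnold's Lagrangian collapse is the system of rays through one point of the
plane. Consider it in any dimension, together with its optical perturbations.
For a function $h$ on $S^n$, let $L_h\subset T^*\R^{n+1}$ be generated by the
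function $\langle q,\omega\rangle-h(\omega)$ on $\R^{n+1}\times S^n$. The
collapse is $L_0$. For small $h$, the rays of $L_h$ are the normals to the
convex hypersurface with the support function $1+h$.

\begin{cor}\label{cor-collapse}
Let $n\geq 2$.

\noindent
(i) If $n\neq 3,7$, then every $L_h$ has a singular point of corank at least
two.

\noindent
(ii) If $n=3$ or $7$, there are arbitrarily $C^\infty$-small $h$ such that
$L_h$ has only folds, cusps and swallowtails. No $L_h$ has only folds and
cusps.

\noindent
(iii) For every $n$ there are arbitrarily $C^\infty$-small $h$ such that all
singular points of $L_h$ but one are folds, cusps and swallowtails.
\end{cor}

Part (iii) gives, in every dimension, a smooth convex hypersurface whose
principal curvatures are pairwise distinct at all points but one. For $n=2$
such a surface is due to Alp\"oge \cite{Al}.

\subsection{Soft singularities of functions}

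Locally a Legendrian submanifold is given by one function. We deduce Theorem A
from a general theorem on differential relations for one function.

Let $J^k$ be the vector bundle of $k$-jets of functions on a manifold $N^n$,
$k\geq 1$. By a {\it fiber} we mean a fiber of $J^k\to J^{k-1}$. It is an
affine space over $S^kT_x^*N$. A {\it principal line} is a line $A+\R\xi^k$ in
a fiber, where $\xi$ is a nonzero covector. The {\it tangent cone} of a closed
set $\Sigma\subset J^k$ at $B\in\Sigma$ consists of all limits of sequences
$(B_j-B)/\delta_j$, where $\delta_j\to+0$ and the points $B_j\in\Sigma$ lie in
the fiber of $B$.

A linear functional $p$ on $S^kT_x^*N$ is the same thing as a homogeneous
polynomial $p(\xi)=p(\xi^k)$ of degree $k$. Thus the annihilator
$\Gamma^\perp$ of a proper subspace $\Gamma\subset S^kT_x^*N$ is a linear
system of polynomials. We call the number
\[
k-\deg\gcd(\Gamma^\perp)
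\]
the {\it reduced order} of $\Gamma$. A hyperplane has reduced order zero.

\begin{defin}
{\rm A closed set $\Sigma\subset J^k$ is {\it soft} if the following holds
whenever a principal line $A+\R\xi^k$ with $A\notin\Sigma$ meets $\Sigma$ at a
point $B$. The tangent cone of $\Sigma$ at $B$ lies in a finite union of
subspaces of reduced order at least two, none of which contains $\xi^k$.}
\end{defin}

In the next theorem all objects depend on a parameter from a compact cube $P$.
Jets are taken along $N$.

\bigskip\noindent
{\bf Theorem C} {\it Let $\Sigma\subset J^k$ be soft. Let $F$ be a continuous
section of $J^k$ over $N\times P$ which avoids $\Sigma$, and let $E$ be a
continuous section of $S^kT^*N$ over $N\times P$ with compact support. Then
there is a smooth function $g$ on $N\times P$, supported in $\{E\neq 0\}$ and
with $j^{k-1}g$ arbitrarily small, such that $F+E+j^kg$ avoids $\Sigma$.}

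\bigskip
If $F$ is a formal solution lying over $j^{k-1}f$, we can take $E=j^kf-F$ and
obtain a genuine solution $f+g$. So Theorem C is a relative, parametric and
$C^{k-1}$-dense $h$-principle.

M.~Gromov's theorem on ample relations \cite{Gr},\cite{EM} does not apply
here, because a line with a point removed is not ample.
J.~Mart\'\i nez-Aguinaga and \'A.~del Pino \cite[Section 7]{MP} showed that,
under mild assumptions, relations on one function fail even their weaker
condition of ampleness up to avoidance. The $h$-principle of V.~Vassiliev
\cite{Va} needs codimension at least $n+2$, whereas a soft set may have
codimension two.

For linear operators with constant coefficients the criterion is exact.

\begin{cor}\label{cor-oper}
(i) Let ${\cal D}$ be a linear differential operator of order $k$ from
functions on a closed manifold $N$ to sections of a vector bundle $W$. Suppose
that at every point its symbol $S^kT^*N\to W$ is onto and has a kernel of
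reduced order at least two. Then ${\cal D}$ is a weak homotopy equivalence
from the space of functions $f$ such that ${\cal D}f$ has no zeros to the
space of sections of $W$ without zeros.

\noindent
(ii) Let $p_1,\ldots,p_c$ be linearly independent real homogeneous polynomials
of degree $k$ in $n$ variables. There is a function $f$ on the $n$-torus such
that $p_1(\partial)f,\ldots,p_c(\partial)f$ have no common zero if and only if
$\deg\gcd(p_1,\ldots,p_c)\leq k-2$.
\end{cor}

A point of a surface in $\R P^3$ is {\it quadratic} if some quadric
approximates the surface there up to order three. Ovsienko and Tabachnikov
\cite{OT} proposed, as a two-dimensional form of Sturm theory, the conjecture
that every closed hyperbolic surface has at least eight quadratic points.

\begin{cor}\label{cor-OT}
There are closed hyperbolic surfaces in $\R P^3$, arbitrarily $C^\infty$-close
to the hyperboloid, which have no quadratic points.
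\end{cor}

\subsection{The role of some of the assumptions}

\begin{rem}
{\rm Theorem A fails for $m=1$: for instance, the front of a closed Legendrian
curve in $J^1\R$ always has singular points. The isotopy in Theorem A cannot
in general be $C^1$-small, since transverse points of corank two survive such
isotopies. Corollary~\ref{cor-oper}(ii) shows that reduced order one cannot be
allowed in Theorem C.}
\end{rem}

\begin{rem}
{\rm The bound $k\leq 4$ in Theorem B is optimal by
Corollary~\ref{cor-collapse}(ii). We do not know whether the points $A_5$ can
always be removed when the cubic form does not exist.}
\end{rem}

\subsection{The basic ideas of the proofs}

As in convex integration, we write the error $E$ as a sum of terms $H\xi^k$
and remove them one at a time. A corrugation concentrates such a term on
disjoint sets so small that $F$ is almost constant on each of them. What
remains is a problem in a single fiber: to travel along a principal line while
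avoiding $\Sigma$, with the help of $k$-th derivatives of periodic functions.

A function of the one variable $y=\xi\cdot x$ does not help, since it keeps us
on the line. We use a second variable. If the reduced order is at least two,
then the equation of $\Gamma$ which vanishes at a generic $\xi$ has a second
characteristic covector, possibly complex. A small wave with this covector
bends the curves along which the corrugation meets $\Sigma$. A quadratic
effect of the bending has nonzero mean and moves the jet off $\Sigma$
(Lemma~\ref{lem-pencil}).

For the relation ``the Hessian is not scalar'' in two variables, an explicit
periodic solution underlies the example of Alp\"oge \cite{Al}, and it
suggested the present approach. Theorem B is an optical counterpart of the
theorem of K.~Igusa \cite{Ig} (see also \cite{EM2}) on higher singularities of
functions. The new difficulty there is that all focal times are coupled
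through one function.

\subsection{The plan of the paper}

Section~\ref{s-corr} contains two lemmas on corrugations. In
Section~\ref{s-A} we prove Theorem A assuming Theorem C. In Section~\ref{s-B}
we prove Theorem B, and in Section~\ref{s-cor} the corollaries. Theorem C is
proved in Section~\ref{s-C}, which depends only on Section~\ref{s-corr}.

\section{Corrugations}\label{s-corr}

{\bf Notational convention.} We write $S^k$ for the space of symmetric
$k$-linear forms on $\R^n$, and $D^k\varphi\in S^k$ for the $k$-th derivative
of a function. A {\it periodic} function is a smooth function on
$\T^n=\R^n/2\pi\Z^n$. Distances in $N\times P$ are measured through a fixed
embedding into some $\R^d$. The norms on jets are chosen so that the
projection $J^k\to J^{k-1}$ does not increase them.

\medskip
Let $\rho$ be a periodic function of one variable with mean value $1$. We
denote by $\hat\rho$ a periodic function with $\hat\rho^{(k)}=\rho-1$. For
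$\sigma=\pm\xi^k$ we have, with the same sign,
\begin{equation}\label{eq-corr}
\sigma+D^k\bigl(\pm\hat\rho(\xi\cdot x)\bigr)=\rho(\xi\cdot x)\,\sigma .
\end{equation}

A section $H\sigma$ of $S^kT^*N$ is {\it primitive} if $\sigma=\pm\xi^k$ is
constant in some chart $U$ and $H\geq 0$ is smooth, with compact support in
$U\times P$. If $N=\T^n$ and $\xi$ is integral, we also allow $U=\T^n$.

Suppose that in each chart we are given a set of covectors whose $k$-th powers
span $S^k$. Then every continuous section $E$ with compact support is a
uniform limit of finite sums of primitive sections which use only these
covectors and are supported in $\{E\neq 0\}$. To see this, take a partition of
unity, expand in a basis, and approximate the positive and negative parts of
the coefficients.

The first lemma is a form of the basic step of convex integration \cite{Gr}.

\begin{lem}\label{lem-corr}
For a primitive section $H\sigma$ there is a constant $h_0$ with the following
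property. For all $\theta,\delta>0$ there are a smooth function $g$ and
finitely many smooth functions $0\leq H_\alpha\leq h_0$, all vanishing
wherever $H$ does, such that

\noindent
(i) the supports of the $H_\alpha$ are pairwise disjoint and have diameter
less than $\theta$;

\noindent
(ii) $|H\sigma+j^kg-\sum_\alpha H_\alpha\sigma|<\delta$, and in particular
$|j^{k-1}g|<\delta$.
\end{lem}

\pf{Proof.} For the $2^d$ classes $c\in(\Z/2)^d$ choose periodic functions
$\rho_c\geq 0$ of one variable, with mean value $1$ and pairwise disjoint
supports. Put $h_0=\max H\cdot\max_c\max\rho_c$.

For a small $\theta'>0$ take a partition of unity $\chi_\alpha$,
$\alpha\in\Z^d$, with $\supp\chi_\alpha$ in the open cube
$\theta'\alpha+(-\theta',\theta')^d$. Write $[\alpha]$ for the class of
$\alpha$ modulo $2$. Different cubes of the same class are disjoint. For a
large integer $1/\varepsilon$ put
\[
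g=\pm\varepsilon^k\sum_\alpha H\chi_\alpha\,
\hat\rho_{[\alpha]}(\xi\cdot x/\varepsilon),\qquad
H_\alpha=H\chi_\alpha\,\rho_{[\alpha]}(\xi\cdot x/\varepsilon).
\]
Then (i) holds. By (\ref{eq-corr}), the left side of (ii) is
$O(\varepsilon)$. \eop

The second lemma is a version of holonomic approximation \cite{EM}. It will be
used for Theorem B.

\begin{lem}\label{lem-islands}
Let $N$ be closed, let $E$ be a continuous section of $S^kT^*N$, and let
$\delta>0$. There are a function $f$ with $|j^{k-1}f|<\delta$ and finitely
many disjoint compact sets of diameter less than $\delta$, outside of which
$|j^kf-E|<\delta$.
\end{lem}

\pf{Proof.} Approximate $-E$ by a finite sum of primitive sections. Apply
Lemma~\ref{lem-corr} to the $i$-th term, with $\theta=\theta_i$ and a small
error, and let $f$ be the sum of the resulting functions. The estimates hold
outside the supports of all the functions $H_\alpha$. It remains to group
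these supports into small disjoint sets.

Suppose that those of the first $i-1$ terms have been grouped into disjoint
compact sets. Choose $\theta_i$ less than $2^{-i-1}\delta$ and less than all
distances between these sets. Then each new support meets at most one old
set. Adjoin it to that set if there is one, and otherwise keep it as a
separate set. The resulting sets are disjoint, and the largest diameter has
grown by at most $2\theta_i$. \eop

\section{Proof of Theorem A}\label{s-A}

Identify an open set ${\cal U}\subset J^1N$ with an open subset of $Y$ by a
contact diffeomorphism. A $2$-jet $B$ over a point of ${\cal U}$ is the same
thing as a Lagrangian plane at that point which projects isomorphically onto
$T_xN$. We use this projection to identify vectors in $B$ with vectors in
$T_xN$.

Let $\Sigma_m\subset J^2$ consist of the jets $B$ over ${\cal U}$ such that
$\dim(B\cap V_t)\geq m$ for some $t\in I$, together with all jets that do not
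lie over ${\cal U}$. It is closed, since $I$ is compact.

\begin{lem}\label{lem-soft}
(i) For each $B$ over ${\cal U}$ there are only finitely many $t\in I$ with
$B\cap V_t\neq 0$.

\noindent
(ii) Let $\dim(B\cap V_t)=1$. Near $(B,t)$ the condition $B'\cap V_s\neq 0$ is
equivalent to $s=\tau(B')$ for a smooth function $\tau$, and the intersection
is spanned by a smooth vector $e(B')$. The derivative of $\tau$ along a fiber
is $C\mapsto c\,C(e,e)$, where $c$ is a smooth function without zeros.

\noindent
(iii) For $m\geq 2$ the set $\Sigma_m$ is soft.
\end{lem}

\pf{Proof.} Fix $B$ and $t$, and put $K=B\cap V_t$. Choose a Lagrangian plane
transverse to both $B$ and $V_t$. The planes transverse to it are graphs of
quadratic forms on $B$. The plane $V_s$ corresponds to a form $Q(s)$, where
$\ker Q(t)=K$ and $\dot Q=\dot Q(t)$ is definite. With a suitable
normalization, the jet $B+C$ corresponds to the form $C+O(|C|^2)$.

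Let $B_j=B+\delta_jC_j$, where $\delta_j\to+0$ and $C_j\to C$. Let $s_j\to t$,
and suppose that vectors $v_j\in B_j\cap V_{s_j}$ converge to $v\in K$. For
$w\in K$ we have $Q(t)(v_j,w)=0$, and therefore
\begin{equation}\label{eq-cross}
\delta_j\bigl(C(v,w)+o(1)\bigr)=(s_j-t)\bigl(\dot Q(v,w)+o(1)\bigr).
\end{equation}
If $B_j=B$, the left side is exactly zero. Taking $w=v\neq 0$, we get $s_j=t$
for large $j$. This proves (i).

If $\dim K=1$, then $\det Q(s)$ has a simple zero at $t$. The implicit
function theorem gives $\tau$ and $e$, and (\ref{eq-cross}) gives
$d\tau(C)=C(e,e)/\dot Q(e,e)$. The same computation applies at nearby jets.
This proves (ii).

Now let $B\in\Sigma_m$ lie on a line $A+\R\xi^2$ with $A\notin\Sigma_m$. The
planes $A$ and $B$ share the hyperplane $\ker\xi$. Consider a value $t\in I$
with $\dim K\geq m$. Since $K\cap\ker\xi\subset A\cap V_t$ has dimension less
than $m$, we have $\dim K=m$ and $\xi|_K\neq 0$. Put
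\[
\Gamma_t=\{C\ :\ C|_K\in\R\,\dot Q|_K\}.
\]
The form $\xi^2|_K$ has rank one and $m\geq 2$, so $\xi^2\notin\Gamma_t$. Take
$e_1,e_2\in K$ orthonormal for $\pm\dot Q$. Then $\Gamma_t^\perp$ contains the
coprime polynomials $\zeta(e_1)^2-\zeta(e_2)^2$ and $\zeta(e_1)\zeta(e_2)$.
Hence $\Gamma_t$ has reduced order two.

Finally, let $C$ belong to the tangent cone of $\Sigma_m$ at $B$, with
$B_j\in\Sigma_m$ as above. Pass to a subsequence so that the corresponding
times $s_j$ converge to one of our finitely many values $t$, and so that
$m$-dimensional subspaces of $B_j\cap V_{s_j}$ converge. Their limit is $K$,
so (\ref{eq-cross}) holds for all $v,w\in K$. Taking $v=w\neq 0$, we see that
$(s_j-t)/\delta_j$ has a finite limit. It follows that $C\in\Gamma_t$. \eop

\begin{prop}\label{prop-graph}
Let $N$ be closed, let ${\cal U}$ contain the zero-section, and let $m\geq 2$.
Let $A$ be a continuous section of $S^2T^*N\subset J^2$ which avoids
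$\Sigma_m$. Then there is an arbitrarily $C^1$-small function $g$, supported
in $\supp A$, such that $j^2g$ avoids $\Sigma_m$ and is homotopic to $A$
through sections avoiding $\Sigma_m$.
\end{prop}

\pf{Proof.} Apply Theorem C with the parameter $s\in[0,1]$ to $F=A$ and
$E=-sA$. We obtain functions $g_s$ with $g_0=0$ such that $(1-s)A+j^2g_s$
avoids $\Sigma_m$. Put $g=g_1$. \eop

\pf{Proof of Theorem A.} As in Gromov's treatment of directed embeddings
\cite{Gr}, we cut the homotopy into small rotations. Fix a compatible complex
structure $J$ on the contact bundle, and let $G_s$ be the homotopy from
$T\Lambda$ to $G$. Along $\Lambda$ it is generated by a time-dependent field
of skew-Hermitian operators, which vanishes where $G_s$ is stationary. Extend
this field to $Y$, with compact support in the prescribed neighborhood, and
integrate it. We obtain unitary automorphisms $u_s$ of the contact bundle with
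$u_0=1$ and $u_s(T\Lambda)=G_s$.

The families $V_t^s=u_{1-s}^{-1}V_t$ are optical. Call a Legendrian
submanifold {\it $s$-good} if all its coranks with respect to $\{V_t^s\}$ are
less than $m$. Then $\Lambda$ is $0$-good, and we need a $1$-good submanifold.
Subdivide $[0,1]$ so that $w=u_{1-s'}^{-1}u_{1-s}$ satisfies $\|w-1\|<1$ on
all of $Y$ for any two consecutive points $s<s'$.

Suppose that $\Lambda'$ is $s$-good. The distribution $w(T\Lambda')$ meets
each $V_t^{s'}=wV_t^s$ in dimension less than $m$. It is transverse to the
orthogonal complement $J(T\Lambda')$ of $T\Lambda'$, because $\|w-1\|<1$.
Identify a neighborhood of $\Lambda'$ with a neighborhood of the zero-section
in $J^1\Lambda'$ so that the cotangent fibers are tangent to $J(T\Lambda')$
along $\Lambda'$. (Any identification can be corrected to have this property
by the flow of a contact Hamiltonian quadratic on the cotangent fibers.)

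Now $w(T\Lambda')$ is a section $A$ as in Proposition~\ref{prop-graph}, for
the family $\{V_t^{s'}\}$. It vanishes where $w=1$. The graphs of $j^1(ag)$,
$0\leq a\leq 1$, form an arbitrarily $C^0$-small Legendrian isotopy from
$\Lambda'$ to an $s'$-good submanifold. The number of steps was fixed in
advance, so the whole isotopy is arbitrarily small. \eop

\section{Proof of Theorem B}\label{s-B}

Let $r\geq 3$, and suppose that $\Psi$ is a continuous field of symmetric
$r$-linear forms on $\Lambda$ which does not vanish on any kernel line. We
will obtain singularities $A_k$ with $k\leq r+1$. This proves both statements,
because for $r=4$ one can take the square of a Riemannian metric.

We work in $J^1\Lambda$. For each $x\in\Lambda$, Lemma~\ref{lem-soft} gives a
neighborhood $O\subset J^2$ of the zero jet at $x$, and finitely many
{\it branches} $(\tau,e)$ on $O$ which account for all intersections
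$B\cap V_t$ with $B\in O$ and $t\in I$. Choose coordinates near $x$, and a
linear function $y$ of them such that $dy$ does not vanish on any of the
finitely many kernel lines at $x$. Shrink $O$ so that the branches extend to a
neighborhood of its compact closure, and so that $c$, $dy(e)$ and
$\Psi(e,\ldots,e)$ are bounded away from zero on it.

Finitely many such sets $O$ cover the zero-section of $J^2$. If $\delta$ is
small, then all $2$-jets of norm less than $2\delta$ over a given set of
diameter less than $\delta$ lie in one of them.

For a $C^2$-small function $f$, substitute $j^2f$ into a branch and put
$w_l(f)=e^{l-2}\tau$ for $l\geq 3$. By Lemma~\ref{lem-soft}(ii) and the chain
rule,
\begin{equation}\label{eq-w}
w_l(f)=c\,D^lf(e,\ldots,e)+a_l(j^{l-1}f)
\end{equation}
with smooth functions $a_l$. For $l\geq 5$ the function $a_l$ is affine in
$D^{l-1}f$. This follows by differentiating the formula for $w_{l-1}$, since
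the first derivatives of $c$ and $e$ involve only $j^3f$. It suffices to find
a $C^{r-1}$-small function for which $w_r$, $w_{r+1}$ and $w_{r+2}$ have no
common zero at the singular points.

Apply Lemma~\ref{lem-islands} with $k=r$ and $E=R\Psi$, where $R$ is a large
constant. The functions $a_r$ are bounded on small jets, independently of $R$.
So if we first choose $R$ large and then $\delta$ small, (\ref{eq-w}) gives
$|w_r(f)|\geq 1$ for all branches outside finitely many disjoint compact sets
$K$ of diameter less than $\delta$.

For each $K$ choose one of the sets $O$ as above, with its linear function
$y_K$. Choose cut-off functions $b_K$, equal to $1$ near $K$, with disjoint
supports in the corresponding charts. Put
\[
f_\varepsilon=f+\varepsilon^{r+1/2}\sum_K b_K\cos(y_K/\varepsilon).
\]
Since $j^rf_\varepsilon\to j^rf$ uniformly, $w_r(f_\varepsilon)\neq 0$ outside
the sets $K$ for small $\varepsilon$. On $K$, formula (\ref{eq-w}) gives
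\begin{align*}
\varepsilon^{1/2}\,w_{r+1}(f_\varepsilon)&=
c\,dy_K(e)^{r+1}\cos^{(r+1)}(y_K/\varepsilon)+O(\varepsilon^{1/2}),\\
\varepsilon^{3/2}\,w_{r+2}(f_\varepsilon)&=
c\,dy_K(e)^{r+2}\cos^{(r+2)}(y_K/\varepsilon)+O(\varepsilon).
\end{align*}
In the second line we used that $a_{r+2}$ is affine in
$D^{r+1}f_\varepsilon=O(\varepsilon^{-1/2})$. The squares of two consecutive
derivatives of the cosine add up to $1$. Hence $w_{r+1}$ and $w_{r+2}$ have no
common zero on $K$ when $\varepsilon$ is small. The graph of
$j^1f_\varepsilon$ is the required submanifold. \eop

\section{Proofs of the corollaries. Lagrangian collapse}\label{s-cor}

\subsection{Hypersurfaces}

Hypersurfaces near $N$ are graphs of functions in a tubular neighborhood
$N\times(-1,1)$. This identifies a neighborhood of the zero-section in $J^1N$
with an open subset of the unit cotangent bundle. The $2$-jets are then the
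Lagrangian planes transverse to the fibers of $Y\to M$.

\pf{Proof of Corollary~\ref{cor-noconj}.} Since there are no conjugate points,
$V_{T+1}$ is transverse to all $V_t$ with $|t|\leq T$. In particular, it is
transverse to $V_0$. Hence it defines a section $A$ which avoids $\Sigma_2$.
Apply Proposition~\ref{prop-graph} and then Theorem B. A $C^1$-small
Legendrian perturbation of a graph is again a graph. \eop

\pf{Proof of Corollary~\ref{cor-hyp}.} If the principal curvatures are
distinct, the principal directions split $TN$. Conversely, a splitting can be
made orthogonal without changing the isomorphism classes of the summands. Take
the operator equal to $j$ on the $j$-th summand as a formal shape operator,
and apply Proposition~\ref{prop-graph} to the family of
Example~\ref{ex-curv}. This proves (i).

If the summands are trivial, then so are the principal line fields of the new
hypersurface, by the homotopy in Proposition~\ref{prop-graph}. Let
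$\theta_1,\ldots,\theta_n$ be the coframe dual to a principal frame. The cubic
form $\sum\theta_j^3$ does not vanish on any kernel line, so Theorem B gives
(ii). Finally, $TN$ is induced from $TS^n$ by the Gauss map, so it is trivial
for $n=3,7$. \eop

\subsection{The collapse}

We first show that swallowtails are rigid.

\begin{prop}\label{prop-rigid}
Let $e$ be a vector field and $\tau$ a real function on a closed simply
connected manifold. Then $e\tau$ and $e^2\tau$ have a common zero.
\end{prop}

\pf{Proof.} Otherwise $(e\tau,e^2\tau)$ is a positive multiple of
$(\sin\vartheta,\cos\vartheta)$ for a smooth real function $\vartheta$. At
points where $\vartheta\in\pi\Z$ we have $e\vartheta=1$. So along a trajectory
the bounded function $\vartheta$ takes each value in $\pi\Z$ at most once, and
$e\tau$ has finitely many zeros. Therefore $\tau$ is eventually monotone along
the trajectory, and is constant on its limit set. This set is nonempty and
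invariant, so $e\tau=e^2\tau=0$ on it, a contradiction. \eop

\pf{Proof of Corollary~\ref{cor-collapse}.} Let $\gamma$ be the round metric.
The Lagrangian projection of $L_h$ is
\[
(\omega,t)\mapsto\nabla h(\omega)+(h(\omega)+t)\,\omega .
\]
Its focal times are $-r_j$, where $r_1,\ldots,r_n$ are the eigenvalues of
$\Hess h+h\gamma$, and its kernels are the eigenspaces. In particular, the
singularities do not change when $h$ is multiplied by a small positive
constant. So we need not keep track of the size of $h$.

If all singular points have corank one, the eigenlines split $TS^n$. They are
orientable, so $S^n$ is parallelizable and $n=3$ or $7$ \cite{BM}. This proves
(i). In this situation Proposition~\ref{prop-rigid} applies to each $r_j$ and
gives a point $A_k$ with $k\geq 4$. This is the second statement of (ii).

For the first statement take $Y=J^1S^n$, with the coordinate $z$ for the value
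of a function. Using the connection, let $V_t$ be the graph of the form
$-(z+t)\gamma$, $t\in\R\cup\infty$. This is an optical family, and the
singularities of the graph of $j^1h$ are those of $L_h$. Starting from a
framing of $S^n$, argue as in the proof of Corollary~\ref{cor-hyp}.

For (iii) we damp a periodic function and transplant it to the sphere, as in
\cite{Al}; compare also \cite{GH}. Apply the same argument to $J^1\T^n$, with
the family of graphs of scalar forms. It gives a periodic function $\varphi$
with the following property:
\begin{quote}
$(*)$ the Hessian has simple eigenvalues $\lambda_j$, and
$(e_j\lambda_j,\,e_j^2\lambda_j,\,e_j^3\lambda_j)\neq 0$ everywhere for the
corresponding unit eigenvector fields $e_j$.
\end{quote}
Put $f=w\varphi$ on $\R^n$, where $w=\exp(-\varepsilon\sqrt{1+|x|^2})$. At each
point $x_0$ the $5$-jet of $f/w(x_0)$ differs from that of $\varphi$ by
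$O(\varepsilon)$, uniformly in $x_0$. So $f$ satisfies $(*)$ for small
$\varepsilon$.

In stereographic coordinates $\gamma=\Omega^2dx^2$, where
$\Omega=2/(1+|x|^2)$. Put $h=\Omega f$. All derivatives of $f$ decay
exponentially, so $h$ extends to a smooth function on $S^n$ which is flat at
the pole. We have
\[
\Hess h+h\gamma=\Omega\,D^2f+(f-x\cdot\nabla f)\,\gamma .
\]
Indeed, this identity is linear in $f$, and it is clear at a point where
$j^1f=0$. It also holds for $f=a+b\cdot x$, since then $h-a$ is the
restriction to $S^n$ of a linear function. Thus the eigenlines are spanned by
the $e_j$, and
\[
r_j=\lambda_j/\Omega+f-x\cdot\nabla f,\qquad e_jr_j=(e_j\lambda_j)/\Omega .
\]
By $(*)$, all singular points on the rays other than that of the pole have
types $A_2$, $A_3$ or $A_4$. At the pole all $r_j$ vanish, so its ray carries
exactly one singular point. \eop

\subsection{Linear operators}

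\pf{Proof of Corollary~\ref{cor-oper}.} (i) The kernel $\Sigma$ of the map
$J^k\to W$ defined by ${\cal D}$ meets each fiber in a translate of the kernel
of the symbol. A line which meets such a translate and does not lie in it is
not parallel to it. So $\Sigma$ is soft.

Let $s_p$, $p\in P$, be sections without zeros, such that $s_p={\cal D}f_p$
for $p\in\partial P$. Extend the functions $f_p$ to all $p\in P$. Let $E_p$ be
the image of ${\cal D}f_p-s_p$ under a right inverse of the symbol, and put
$F_p=j^kf_p-E_p$. Apply Theorem C to $F$ and $aE$, with an additional
parameter $a\in[0,1]$. It deforms the family $s_p$, relative to $\partial P$
and without creating zeros, into a family of the form ${\cal D}(f_p+g_p)$.
This proves (i).

(ii) Sufficiency follows from (i). Let $G$ be the greatest common divisor of
the $p_i$. If $\deg G=k-1$, then each $p_i(\partial)f$ is a first derivative
of $G(\partial)f$, and they all vanish at a maximum of this function. If
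$\deg G=k$, then $c=1$ and $p_1(\partial)f$ has mean value zero. \eop

\pf{Proof of Corollary~\ref{cor-OT}.} The hyperboloid is a torus with
coordinates $u,v$ along its rulings. Consider its perturbation by a function
$\varepsilon f$, as in \cite[Section 3]{OT}. It is computed there that the
quadratic points of the perturbed surface are the common zeros of two
functions which, up to nonzero factors, equal
\[
\varepsilon(f_{uuu}+f_u)+O(\varepsilon^2),\qquad
\varepsilon(f_{vvv}+f_v)+O(\varepsilon^2).
\]
The polynomials $\xi_1^3$ and $\xi_2^3$ are coprime. By
Corollary~\ref{cor-oper}(i) we can choose $f$ so that the two leading terms
have no common zero. For small $\varepsilon>0$ the perturbed surface is
hyperbolic and has no quadratic points. \eop

\section{Proof of Theorem C}\label{s-C}

We say that a closed set $\Sigma\subset J^k$ is {\it avoidable} if the
conclusion of Theorem C holds for it, for all $P$, $F$ and $E$. A closed set
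$\Gamma\subset S^k$ is called avoidable if the subset $\{D^kf\in\Gamma\}$ of
the jet space of $\T^n$ is avoidable.

\subsection{Reduction to a single fiber}

\begin{defin}\label{def-pass}
{\rm Let $Z$ be a closed subset of an affine space over $S^k$, let
$A\notin Z$, and let $\sigma=\pm\xi^k$. The ray $(A,\sigma)$ is
{\it passable} if for every $h_0>0$ there is a smooth family of periodic
functions $\varphi_h$, $0\leq h\leq h_0$, such that $\varphi_0=0$ and
\[
A+h\sigma+D^k\varphi_h(x)\notin Z\qquad\mbox{for all $h$ and $x$.}
\]
For a set $\Sigma\subset J^k$ and a chart of $N$, we apply this definition to
the intersections of $\Sigma$ with the fibers.}
\end{defin}

\begin{rem}\label{rem-start}
{\rm In place of $\varphi_0=0$ it is enough to know that $A+sD^k\varphi_0$
avoids $Z$ for $0\leq s\leq 1$. Indeed, by compactness the same then holds for
$A+h\sigma+sD^k\varphi_h$ with small $h$, and we can cut the family off near
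$h=0$.}
\end{rem}

The next lemma does not require the families $\varphi_h$ to depend
continuously on $A$.

\begin{lem}\label{lem-local}
Let $F$ be a continuous section avoiding a closed set $\Sigma\subset J^k$, and
let $H\sigma$ be primitive. Suppose that the ray $(F(z),\sigma)$ is passable
for every $z\in\supp H$. Then there is a smooth function $g$, vanishing
wherever $H$ does and with $j^{k-1}g$ arbitrarily small, such that
$F+H\sigma+j^kg$ avoids $\Sigma$.
\end{lem}

\pf{Proof.} Take $h_0$ from Lemma~\ref{lem-corr}. For each $z\in\supp H$
choose a family $\varphi_h$, $0\leq h\leq h_0$, as in
Definition~\ref{def-pass}. For $z'$ in some neighborhood of $z$, the jets
\begin{equation}\label{eq-model}
F(z')+h\sigma+D^k\varphi_h(x'),\qquad 0\leq h\leq h_0,\quad x'\in\T^n,
\end{equation}
stay at a distance from $\Sigma$ which is bounded below. Cover $\supp H$ by
finitely many such neighborhoods. Let $\theta$ be a Lebesgue number of this
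cover, and let $3\delta>0$ be a common lower bound for the distances. We may
take $\delta$ as small as we wish.

Lemma~\ref{lem-corr} gives a function $g'$ and functions $H_\alpha$. The
support of each $H_\alpha$ lies in one of the chosen neighborhoods; let
$\varphi^\alpha_h$ be the corresponding family. For a large integer $1/\kappa$
put
\[
g''(x,p)=\kappa^k\sum_\alpha\varphi^\alpha_{H_\alpha(x,p)}(x/\kappa).
\]
The term with index $\alpha$ vanishes wherever $H_\alpha$ does. Moreover,
\[
j^kg''=\sum_\alpha\bigl(D^k\varphi^\alpha_h\bigr)(x/\kappa)
\Big|_{h=H_\alpha(x,p)}+O(\kappa).
\]
At each point at most one $H_\alpha$ is nonzero. Hence, for small $\kappa$,
the section $F+H\sigma+j^k(g'+g'')$ lies within $2\delta$ of a jet of the form
(\ref{eq-model}) at every point of $\supp H$. Elsewhere it equals $F$. Put
$g=g'+g''$. \eop

\begin{cor}\label{cor-local}
Suppose that for each chart of an atlas there are covectors $\xi$, whose
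$k$-th powers span $S^k$, such that all rays $(A,\pm\xi^k)$ with
$A\notin\Sigma$ are passable. Then $\Sigma$ is avoidable.
\end{cor}

\pf{Proof.} Write $E$ as a finite sum of primitive sections, which use these
covectors and are supported in $\{E\neq 0\}$, plus a remainder so small that
it can be added to $F$. Apply Lemma~\ref{lem-local} to the terms in turn,
replacing $F$ by $F+H\sigma+j^kg$ each time. \eop

\subsection{Crossing a singular point}

\begin{lem}\label{lem-crossing}
Let $Z$, $A$ and $\sigma$ be as in Definition~\ref{def-pass}. Suppose that at
each point $B$ of $Z$ on the ray, the tangent cone of $Z$ lies in an avoidable
set $\Gamma$ which is a finite union of subspaces of codimension two and does
not contain $\sigma$. Then the ray is passable.
\end{lem}

\pf{Proof.} Each such point $B$ is isolated among the points of $Z$ on the
ray, because $\pm\sigma\notin\Gamma$. So a compact segment of the ray contains
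finitely many of them. It suffices to construct $\varphi_h$ near each of them
and to put $\varphi_h=0$ elsewhere.

The complement of $\Gamma$ is connected. Choose a path $\beta(s)$,
$-1\leq s\leq 1$, in this complement, with $\beta(s)=s\sigma$ near $s=\pm1$.
Apply the avoidability of $\Gamma$ with the parameter $s$ to $F=\beta(s)$ and
$E=s\sigma-\beta(s)$. We get periodic functions $g_s$, vanishing for $s$ near
$\pm1$, such that the compact set
\[
{\cal K}=\{s\sigma+D^kg_s(x)\ :\ |s|\leq 1,\ x\in\T^n\}
\]
is disjoint from $\Gamma$. By the definition of the tangent cone,
$B+\delta{\cal K}$ is disjoint from $Z$ for all small $\delta>0$. If
$B=A+b\sigma$, put $\varphi_{b+\delta s}=\delta g_s$. \eop

\subsection{One subspace and two variables}

\begin{lem}\label{lem-pencil}
Let $n=2$. A subspace $\Gamma\subset S^k$ of codimension two and reduced order
at least two is avoidable.
\end{lem}

\pf{Proof.} The system $\Gamma^\perp$ is spanned by $Gp_0$ and $Gq_0$, where
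$p_0$ and $q_0$ are coprime binary forms of degree at least two. Consider the
map $R=[p_0:q_0]$ of $\C P^1$ to itself. For all but finitely many rational
directions $\xi$, the value $R(\xi)$ is regular and is not attained at a zero
of $G$. The $k$-th powers of these $\xi$ span $S^k$. By
Corollary~\ref{cor-local} it suffices to show that the rays $(A,\sigma)$,
$\sigma=\pm\xi^k$, are passable.

Choose coordinates $x,y$ on $\T^2$, by a change in $SL_2(\Z)$, so that
$\xi=dy$. Since $G(\xi)\neq 0$, there is a basis $p,q$ of $\Gamma^\perp$ with
$p(\sigma)=1$ and $q(\sigma)=0$. The set $R^{-1}(R(\xi))$ contains a point
other than $\xi$. It has the form $\zeta=dx+\mu\,dy$ with $\mu\in\C$, and
\begin{equation}\label{eq-zeta}
q(\zeta)=0,\qquad p(\zeta)\neq 0 .
\end{equation}

If the ray misses $\Gamma$, take $\varphi_h=0$. Otherwise $q(A)=0$ and
$p(A)<0$. Choose a periodic function $\rho(y)$ with mean value $1$ which
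vanishes near $y=0$. We look for $\varphi_h$ in the form
$\pm h\hat\rho(y)+v$, where $v=v(h,x,y)$. Put $u=p(A)+h\rho(y)$. By
(\ref{eq-corr}), we need the two functions
\[
u+p(\partial)v,\qquad q(\partial)v
\]
to have no common zero.

We first construct $v$ on the cylinder $0\leq y\leq 2\pi$. Put
\[
v_1=\re e^{i(x+\mu y)},\qquad
a=p(\partial)v_1=\re\bigl(i^kp(\zeta)e^{i(x+\mu y)}\bigr).
\]
By (\ref{eq-zeta}) we have $q(\partial)v_1=0$, and the mean value $\nu(y)$ of
$a^2$ with respect to $x$ is positive. Next we solve the equations
\[
q(\partial)v_2=ua,\qquad q(\partial)v_3=a^2-\nu .
\]
Their right sides have the form $\re\bigl(b(h,y)e^{ilx}\bigr)$, with $l=1$ and
$l=2$ respectively. They therefore reduce to the ordinary differential
equations $q(il,\partial_y)\psi=b$ on $[0,2\pi]$. The operators
$q(il,\partial_y)$ have constant coefficients, and they are nonzero because
$q$ is a nonzero homogeneous polynomial. So there are solutions depending
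smoothly on $h$.

Put $v=\varepsilon v_1+\varepsilon^2v_2+\varepsilon^3v_3$. Uniformly for
$0\leq h\leq h_0$ we have
\begin{align*}
u+p(\partial)v&=(u+\varepsilon a)+O(\varepsilon^2),\\
q(\partial)v&=\varepsilon^2a\,(u+\varepsilon a)-\varepsilon^3\nu .
\end{align*}
At a zero of the first function the second one equals
$-\varepsilon^3\nu+O(\varepsilon^4)$, which is nonzero for small
$\varepsilon>0$.

To make $v$ periodic, multiply it by a fixed function of $y$ which equals $1$
near $\supp\rho$ and vanishes near $0$ and $2\pi$. Outside $\supp\rho$ the
first function equals $p(A)+O(\varepsilon)$, so no common zeros appear. For
$h=0$ we have $u=p(A)$ everywhere, so Remark~\ref{rem-start} applies. \eop

\subsection{Several subspaces}

\begin{prop}\label{prop-arr}
For any $n$, a finite union $\Gamma\subset S^k$ of subspaces $\Gamma_i$ of
codimension two and reduced order at least two is avoidable.
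\end{prop}

\pf{Proof.} Let $\Gamma_i^\perp$ be spanned by $G_ip_i$ and $G_iq_i$, with
$p_i$ and $q_i$ coprime. The common zeros of $p_i$ and $q_i$ have codimension
at least two in $\C P^{n-1}$. Hence on a generic two-dimensional plane $\Pi$
of covectors each $G_i$ is nonzero, and each pair $p_i,q_i$ stays coprime.
Then $\Gamma_i\cap S^k\Pi$ has codimension two and reduced order at least two
in $S^k\Pi$.

Take such a plane $\Pi$ which is rational, and an integral covector
$\xi\in\Pi$ with $\xi^k\notin\Gamma$. The directions $\xi$ obtained in this
way are dense. By Corollary~\ref{cor-local} it suffices to show that the rays
$(A,\sigma)$, $\sigma=\pm\xi^k$, are passable.

Complete $\xi$ to a basis $\eta,\xi$ of $\Pi$ consisting of integral
covectors. We use only functions pulled back by the map
$(\eta,\xi):\T^n\to\T^2$. Their $k$-th derivatives lie in $S^k\Pi$. So we may
work in two variables $x,y$, with $\xi=dy$, and with the set
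\[
Z=\Gamma\cap(A+S^k\Pi).
\]
This is a finite union of distinct affine subspaces $Z_i$ of codimension two
in $A+S^k\Pi$. Put
\[
X=\bigcup_{i\neq j}\bigl((Z_i\cap Z_j)+\R\sigma\bigr).
\]
It is a finite union of affine subspaces of codimension at least two. If
$A'\notin Z\cup X$, then each point of $Z$ on the ray $(A',\sigma)$ belongs to
only one $Z_i$. Such a ray is passable by Lemmas~\ref{lem-crossing} and
\ref{lem-pencil}.

Now consider the given point $A$, which may lie in $X$. By Thom's
transversality theorem there is an arbitrarily $C^k$-small periodic function
$\varphi(x,y)$ such that $F=A+D^k\varphi$ lies in $X$ at only finitely many
points of $\T^2$. We take it so small that $A+sD^k\varphi$ avoids $Z$ for
$0\leq s\leq 1$. Choose a periodic function $\rho(y)\geq 0$ with mean value
$1$ which vanishes near the $y$-coordinates of these points.

Put $H=h\rho(y)$, with the parameter $h\in[0,h_0]$. Over $\supp H$ all rays
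$(F,\sigma)$ are passable. Lemma~\ref{lem-local}, applied on $\T^2$, gives
functions $g_h$ with $g_0=0$ such that $F+h\rho\,\sigma+D^kg_h$ avoids $Z$. By
(\ref{eq-corr}) this section equals $A+h\sigma+D^k\varphi_h$, where
\[
\varphi_h=\varphi\pm h\hat\rho(y)+g_h .
\]
Remark~\ref{rem-start} shows that the ray $(A,\sigma)$ is passable. \eop

\subsection{End of the proof of Theorem C}

Let $\Sigma$ be soft. Consider, in any chart, a ray $(A,\pm\xi^k)$ with
$A\notin\Sigma$, and a point $B\in\Sigma$ on it. The tangent cone at $B$ lies
in a finite union of subspaces $\Gamma_i$ of reduced order at least two which
do not contain $\xi^k$.

We can enlarge each $\Gamma_i$ to a subspace of codimension two with the same
properties. Write $\Gamma_i^\perp=G\cdot W$, where the polynomials in $W$ have
no common factor. Choose $p\in W$ with $G(\xi)p(\xi)\neq 0$. For each
irreducible factor of $p$, the members of $W$ divisible by it form a proper
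subspace. So some $q\in W$ is coprime to $p$. Replace $\Gamma_i$ by the common
kernel of $Gp$ and $Gq$.

By Proposition~\ref{prop-arr} the union of the enlarged subspaces is
avoidable. By Lemma~\ref{lem-crossing} the ray is passable. By
Corollary~\ref{cor-local} the set $\Sigma$ is avoidable. \eop

\end{document}
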